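\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{No solitary capillary waves in 3-d deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deep water carries solitary waves when gravity and surface tension act together. Ifrim and Tataru showed that in two dimensions neither force can sustain such a wave by itself, and left the higher dimensional problem open. Three dimensional gravity waves were recently ruled out by Lokharu and Nilsson.

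Here we treat the remaining three dimensional case, that of pure capillary waves. We prove that there are no solitary waves whose slope is $O(|x|^{-1-\epsilon})$ and whose velocity vanishes at infinity. No smallness, symmetry or sign is assumed, and the surface need not be a graph. For nonzero speed, the proof only uses the equations outside a ball.
\end{abstract}

\maketitle

\section{Introduction}

A solitary wave is a disturbance of the surface of an ideal fluid which travels without changing shape and dies out in every horizontal direction. Whether such waves exist depends on the restoring forces, on the depth and on the dimension. This article is concerned with irrotational flows of infinite depth.

In two dimensions the picture is well understood. Gravity/capillary solitary waves were constructed by Iooss and Kirrmann \cite{IK}. Hur \cite{Hur1} excluded pure gravity waves with $|x|^{-1-\epsilon}$ decay. Ifrim and Tataru \cite{IT} then excluded both pure gravity and pure capillary waves at critical regularity, with no decay rate; see also \cite{IPTT} for capillary waves in finite depth. These nonexistence proofs rely on conformal coordinates, and the higher dimensional question is posed as an open problem in \cite{IT}.

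In three dimensions, gravity/capillary solitary waves were found by Buffoni, Groves and Wahl\'en \cite{BGW}. For pure gravity waves, following partial results of Craig \cite{Craig} and Wheeler \cite{Wheeler}, nonexistence was recently proved by Lokharu and Nilsson \cite{LN}, for elevations in $H^1\cap W^{1,\infty}$ and potentials in $H^1\cap L^\infty$. Much less is known about pure capillary waves. The dispersive decay proved by Germain, Masmoudi and Shatah \cite{GMS} excludes those which are small in suitable weighted norms. The integral identities in \cite{Hur2,LN} allow for surface tension, but are then no longer coercive. The one in \cite{LN}, for instance, excludes profiles which are invariant under the exchange of the two horizontal coordinates. We know of no earlier nonexistence result for general capillary waves of large amplitude.

Our aim is to prove such a result. The difficulty is that we have neither conformal coordinates nor a coercive integral identity. We look instead at the far field, where even a large wave is nearly linear. The linearized equations do admit decaying solutions there. We show, however, that the quadratic self-interaction of any algebraic tail has a sign, while the linear terms which should cancel it are odd. This forces rapid decay, and a unique continuation argument at infinity completes the proof.

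\subsection{The Eulerian equations}
We write $X=(x,z)=(x_1,x_2,z)$ for points in $\R^3$. In a frame which moves with the wave velocity $ce_1$, the fluid occupies a connected open set $\Omega$ with $C^2$ boundary $\Gamma$ and outer unit normal $\nu$. The velocity is $\nabla\phi$, with $\phi\in C^1(\overline\Omega)$. With surface tension $\sigma>0$ and no gravity, the equations are
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\Delta\phi=0 &&\text{in }\Omega,\\
&(\nabla\phi-ce_1)\cdot\nu=0 &&\text{on }\Gamma,\\
&-c\,\partial_1\phi+\tfrac12|\nabla\phi|^2+\sigma\dv_\Gamma\nu=0 &&\text{on }\Gamma.
\end{aligned}
\right.
\end{equation}
We assume that outside some ball $\Omega$ coincides with a subgraph $\{z<\eta(x)\}$. Inside the ball its shape and topology are arbitrary.

\subsection{Scale invariance and decay at infinity}
If $c\neq0$, we may measure lengths in units of $\sigma/c^2$ and the potential in units of $-\sigma/c$. This reduces \eqref{ww} to the case
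\begin{equation}\label{normal}
c=-1,\qquad \sigma=1.
\end{equation}
Our localization assumption is that, for some $\epsilon\in(0,1)$,
\begin{equation}\label{decay}
\nabla\eta(x)=O(|x|^{-1-\epsilon})\quad\text{as }|x|\to\infty,\qquad
\nabla\phi(X)\to0\quad\text{as }|X|\to\infty .
\end{equation}
The surface energy is finite exactly when $\nabla\eta$ is square integrable near infinity. Thus \eqref{decay} covers every power bound on the slope which guarantees finite surface energy. No rate is imposed on the velocity, and nothing is assumed about higher derivatives.

\subsection{The non-existence result}
Our main result is the following.

\begin{theorem}\label{t:main}
Let $\sigma>0$ and $c\in\R$. If $(\Omega,\phi)$ solves \eqref{ww} and satisfies \eqref{decay}, then $\Omega$ is a half-space and $\phi$ is constant.
\end{theorem}

Together with \cite{LN}, this answers the question of \cite{IT} in three dimensions for both forces, within the respective classes of localized solutions. Unlike the two dimensional theorem in \cite{IT}, ours does require a decay rate; we do not treat waves which are merely of finite energy.

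For $c\ne0$ we derive Theorem~\ref{t:main} from a stronger statement, which is local at infinity.

\begin{theorem}\label{t:ext}
Let $\sigma>0$, $c\neq0$, $\eta\in C^2(\R^2)$ and $\Omega=\{z<\eta(x)\}$. Suppose that, outside some ball, $\phi$ is $C^1$ in $\overline\Omega$ and \eqref{ww} holds. If \eqref{decay} is satisfied, then $\eta$ and $\phi$ are constant outside a larger ball.
\end{theorem}

This is a nonlinear phenomenon. The corresponding statement for the linearized equations is false, see Section~\ref{s:comments}.

In Section~\ref{s:half} we move the problem to a half-space, and in Section~\ref{s:lin} we prove the main linear estimate. The last three sections show successively that the wave does not oscillate at infinity, that it decays faster than any power, and that it vanishes. The general plan of gaining decay by dividing by a symbol with real zeros comes from the linear Rellich type theorems of H\"ormander \cite{H73} and Agmon \cite{Agmon}. Far field expansions were used for deep water waves with gravity by Wheeler \cite{Wheeler}. Other borrowed devices are credited where they appear.

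\section{The equations in a half-space}\label{s:half}

Until Section~\ref{s:end} we work under the hypotheses of Theorem~\ref{t:ext}, with the normalization \eqref{normal}. By \eqref{decay}, $\eta$ has a limit at infinity. We take it to be zero, so that $\eta=O(|x|^{-\epsilon})$. Setting $V(x)=\nabla\phi(x,\eta(x))$, the boundary conditions for large $|x|$ are
\begin{equation}\label{bc}
V_3-\nabla\eta\cdot(V_1,V_2)=\partial_1\eta,\qquad
V_1+\tfrac12|V|^2=\Delta\eta+\K,
\end{equation}
where $\K=\dv\big[((1+|\nabla\eta|^2)^{-1/2}-1)\nabla\eta\big]$ is cubic.

We denote $\HH=\{z<0\}$ and $A_R=\{x\in\R^2:R<|x|<2R\}$. If $u$ and all its derivatives are bounded on $\R^2$ or on $\HH$, then Sobolev embedding and interpolation give
\begin{equation}\label{interp}
|\partial^\alpha u(X)|\lesssim_{u,\alpha,\theta}\|u\|_{L^2(B(X,1))}^{\theta},\qquad 0<\theta<1,
\end{equation}
where the ball is taken relative to the domain.

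\subsection{Extension across the free surface}
All derivatives of $\eta$ and $\phi$ of positive order are bounded near infinity, up to the boundary. Indeed, by \eqref{bc} the mean curvature is bounded. Since $\nabla\eta\to0$, the $W^{2,q}$ estimates on unit discs give a uniform $C^{1,1/2}$ bound for $\eta$. The Neumann condition then gives a uniform $C^{1/2}$ bound for $\nabla\phi$. From here we apply Schauder estimates to the two equations in turn.

We modify $\eta$ and $\phi$ in a bounded set, and apply Seeley's extension \cite{Seeley} in the $z$ variable to $\phi(x,z)-\phi(x,\eta(x))$. This allows us to assume that $\eta\in C^\infty(\R^2)$ and $\phi\in C^\infty(\R^3)$, with all derivatives of positive order bounded. For $|z|,|z_0|\le|\eta(x)|$ and any $M\geq 1$ we then have
\begin{equation}\label{taylor}
\partial^\alpha\phi(x,z)=\sum_{l<M}\frac{(z-z_0)^l}{l!}\,\partial_z^l\partial^\alpha\phi(x,z_0)+O(|x|^{-M\epsilon}).
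\end{equation}
Hence polynomial decay bounds for all the derivatives of $\phi$ pass from $\HH$ to $\Omega$ and back.

We now define $f,g_1,g_2$ by
\begin{equation}\label{lin}
\left\{
\begin{aligned}
&\Delta\phi=f&&\text{in }\HH,\\
&\partial_z\phi=\partial_1\eta+g_1&&\text{on }z=0,\\
&\partial_1\phi=\Delta\eta+g_2&&\text{on }z=0,
\end{aligned}
\right.
\end{equation}
and write $\psi(x)=\phi(x,0)$. For large $|X|$ the function $f$ vanishes below $\Gamma$, and therefore to infinite order on $\Gamma$. Thus $f$ is supported in a slab $-h\le z\le0$, and
\begin{equation}\label{f}
|\partial^\alpha f(x,z)|\lesssim_{\alpha,M}|\eta(x)|^M\qquad\text{for all $M$ and large }|x|.
\end{equation}
In particular $f$ is a Schwartz function on $\overline\HH$. By \eqref{bc}, for large $|x|$ we have
\begin{equation}\label{g}
\begin{aligned}
g_1&=\partial_z\phi(x,0)-V_3+\nabla\eta\cdot(V_1,V_2),\\
g_2&=\partial_1\phi(x,0)-V_1-\tfrac12|V|^2+\K .
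\end{aligned}
\end{equation}

\subsection{The Dirichlet problem}
By a \emph{multipole} we mean a finite linear combination of the functions $\partial^\alpha|X|^{-1}$. The next lemma is the usual multipole expansion, with a constant which is essentially uniform in the order. Subtracting Taylor polynomials from the Newton kernel in this way is a familiar device in unique continuation, see \cite{Sawyer}.

\begin{lemma}\label{l:dir}
Let $a>0$ be noninteger. Let $u\in C^2(\overline\HH)$ tend to zero at infinity and satisfy
\[
|u(x,0)|\le M|x|^{-a},\qquad |\Delta u(X)|\le M|X|^{-a-2}.
\]
Then there is a multipole $u_0$, odd in $z$ and with homogeneous components of degrees in $(-a,-2]$, such that for every $\theta\in(0,1)$
\[
|u(X)-u_0(X)|\le \frac{C_\theta}{\operatorname{dist}(a,\mathbb Z)}\,M(\theta|X|)^{-a}.
\]
\end{lemma}

\begin{proof}
We represent $u$ using the Poisson kernel $P(X,y)=(2\pi)^{-1}\partial_z|X-(y,0)|^{-1}$ and the Green function $\mathcal G(X,Y)$ of $\HH$. Expand these as $\sum P_l$ and $\sum\mathcal G_l$, in homogeneous polynomials of degree $l$ in the source variable. The coefficients are multipoles in $X$ which are odd in $z$. The standard bounds for Gegenbauer and Legendre polynomials give
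\[
|P_l|\lesssim(l+1)^2|y|^l|X|^{-l-2},\qquad |\mathcal G_l|\lesssim|Y|^l|X|^{-l-1},\qquad \mathcal G_0=0 .
\]
Let $u_0$ be the total contribution of the terms $P_l$ with $l+2<a$ and $\mathcal G_l$ with $l+1<a$. These integrals converge.

To estimate $u-u_0$ we split the sources at radius $\theta|X|$. In the outer region the full kernels contribute at most $C(1+a^{-1})M(\theta|X|)^{-a}$. It remains to integrate the subtracted terms over the outer region, and all the other terms over the inner region. In either case $P_l$ contributes at most
\[
CM(\theta|X|)^{-a}\,\frac{(l+1)^2\theta^{l+2}}{|l+2-a|},
\]
and $\mathcal G_l$ at most $CM(\theta|X|)^{-a}\theta^{l+1}/|l+1-a|$. Summing in $l$ gives the result.
\end{proof}

\subsection{The decay of the velocity}

\begin{lemma}\label{l:vel}
For every $b<1+\epsilon$, the functions $\nabla\eta$, $\nabla\phi$ and all their derivatives are $O(|X|^{-b})$, in $\R^2$ and in $\HH\cup\Omega$ respectively.
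\end{lemma}

\begin{proof}
By \eqref{interp} and \eqref{taylor} it suffices to bound $\nabla\phi$ in $\HH$. Suppose that $\nabla\phi=O(|X|^{-a})$ there, which is true for $a=0$. Below, $a'$ stands for an arbitrary exponent with $0<a'<\min(a+\epsilon,1+\epsilon)$.

By \eqref{interp}, \eqref{taylor} and the first equation in \eqref{bc}, we have $\partial_z\phi(x,0)=O(|x|^{-a'})$. As $a'<2$, Lemma~\ref{l:dir} gives $\partial_z\phi=O(|X|^{-a'})$. Using \eqref{interp} for bounded $z$, and interior estimates for harmonic functions otherwise, we get $\nabla\partial_z\phi=O(|X|^{-a'}\langle z\rangle^{-1})$. Integration from $z=-\infty$ yields $\nabla\phi=O(|X|^{-a'}\log|X|)$. Finitely many such steps prove the lemma.
\end{proof}

In particular $\nabla\eta\in H^\infty(\R^2)$. Also, $\phi$ has a limit at infinity in $\HH\cup\Omega$, which we take to be zero.

\section{A linear estimate}\label{s:lin}

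Eliminating one of the unknowns in \eqref{lin} leads to the Fourier multiplier $p(k,|k|)$, where
\[
p(\zeta,\lambda)=\zeta_1^2-\lambda^3 .
\]
This symbol vanishes on a curve with two cusps at the origin, and it is not smooth there. The zeros cost one power of decay. The singularity produces an algebraic tail, which we compute explicitly.

Let $\mu$ be a finite positive measure on $[-h,0]$. For a function $T(y,z)$ we set
\[
\widetilde T(\zeta,\lambda)=\iint e^{-i\zeta\cdot y+\lambda z}\,T(y,z)\,dy\,d\mu(z),
\qquad \|T\|=\sup_z\|T(\cdot,z)\|_{L^2(\R^2)} .
\]

\begin{proposition}\label{p:lin}
Let $0<\theta<\theta'<1$ and $s>1$, and let $q(\zeta,\lambda)$ be a quadratic monomial. Every direction in $\R^2$ has a conic neighborhood $\mathcal C$ for which there are $t_0,\kappa>0$ and a unit vector $v$, with $v\cdot x\ge\theta'|x|$ in $\mathcal C$, such that the following holds.

Suppose that $u\in L^2(\R^2)$ solves
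\[
p(k,|k|)\,\hat u(k)=q(k,|k|)\,\widetilde T(k,|k|).
\]
Let $R$ be large, and let $T=T^{in}+T^{out}$, with supports in $|y|\le\theta R$ and $|y|\ge\theta R/2$ respectively. Then
\begin{equation}\label{linest}
\|u-u_R\|_{L^2(\mathcal C\cap A_R)}\lesssim e^{-\kappa R}\|T^{in}\|+\||y|^sT^{out}\|,
\end{equation}
uniformly in $R$, $u$ and $T$, where
\begin{equation}\label{tail}
u_R(x)=\frac{i}{4\pi^2}\int_0^{t_0}\!\!\int_{-t}^te^{ix\cdot\zeta}
\left[\frac{q\widetilde{T^{in}}}{p}(\zeta,\lambda)-\frac{q\widetilde{T^{in}}}{p}(\zeta,-\lambda)\right]d\rho\,dt .
\end{equation}
Here $\zeta=itv+\rho v^\perp$ and $\lambda=i\sqrt{t^2-\rho^2}$, and $|p(\zeta,\pm\lambda)|\gtrsim t^2$ on the region of integration.
\end{proposition}

\begin{proof}
Let $\omega$ be the unit vector in the given direction.

\medskip
{\bf STEP 1.} We begin with the symbol. For $\zeta=k+itv$ let $\lambda=\sqrt{\zeta\cdot\zeta}$, with $\Re\lambda\ge0$. We claim that each $k_0\in\R^2\cup\{\infty\}$ has a neighborhood $O$, a unit vector $v$ with $v\cdot\omega>\theta'$, and polynomials $p_\beta$ converging to $p$ as $\beta\to0$, so that
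\begin{equation}\label{symb}
|p_\beta(\zeta,\lambda)|\gtrsim(t+\beta)|\zeta|^2,\qquad |p(k,|k|)|\le|p_\beta(k,|k|)|
\end{equation}
for $k\in O$ and all small $t\ge0$, $\beta>0$.

If $k_0=\infty$, or if $p(k_0,|k_0|)\neq0$, we take $p_\beta=p$ and $v=\omega$. If $k_0\ne0$ is a zero, then $k\cdot\nabla_k\, p(k,|k|)=-|k|^3\ne0$ at $k_0$. So we can choose $v$ for which the derivative of $p(k,|k|)$ along $v$ is nonzero at $k_0$. We take $p_\beta=p\pm i\beta$, with the sign of this derivative. Then $|\Im p_\beta|\gtrsim t+\beta$.

If $k_0=0$, we choose $v$ with $v_1\neq0$ and set
\[
p_\beta=w^2-\lambda^3,\qquad w=\zeta_1+i\beta v_1,\qquad |\Im w|=(t+\beta)|v_1| .
\]
When $|w|^2\ge2|\zeta|^3$ we have $|p_\beta|\ge\frac12|w|^2\gtrsim(t+\beta)|\zeta|^{3/2}$. Otherwise $t\lesssim|\zeta|^{3/2}$, so $t\ll|k|$ and $\lambda^{3/2}=|k|^{3/2}+O(t|k|^{1/2})$. Then both factors $w\pm\lambda^{3/2}$ of $p_\beta$ have imaginary part of size $t+\beta$, and one of them has modulus at least $|\lambda|^{3/2}\approx|\zeta|^{3/2}$. This proves the first bound in \eqref{symb}. The second follows from the same factorization. If $|k|\le t$ we are in the first alternative, and so
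\begin{equation}\label{cut}
|p_\beta(\zeta,\pm\lambda)|\gtrsim t^2 .
\end{equation}

By compactness we select a finite cover $O_j$, with directions $v^j$. Here $O_0$ and $v=v^0$ correspond to the origin, and the other sets avoid a fixed disc $|k|\le r_0$. We choose $\mathcal C$ so that $v^j\cdot x\ge\theta'|x|$ in $\mathcal C$ for all $j$.

\medskip
{\bf STEP 2.} Next we shift the contour of integration, using Ehrenpreis cutoffs and their almost analytic extensions, as in \cite[Sections 1.4 and 8.4]{H}. Given $N\ge1$, convolve a fixed partition of unity subordinate to the cover with $N+1$ copies of a mollifier whose radius is a small multiple of $1/N$. This gives a partition of unity $\chi_j$, still subordinate to $O_j$, with
\[
|(v^j\cdot\nabla)^l\chi_j|\le(C_0N)^l,\qquad l\le N+1,
\]
where $C_0$ is independent of $N$. We fix $t_0<r_0/2$ so that Step 1 applies for $t\le t_0$, and so that $eC_0t_0\le e^{-1}$.

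Let $E_j$ be the bounded multiplier with symbol $\chi_je^{z|k|}(q/p_\beta)(k,|k|)$. By \eqref{symb} and dominated convergence,
\begin{equation}\label{rep}
u=\lim_{\beta\to0}\sum_j\int E_jT(\cdot,z)\,d\mu(z)\qquad\text{in }L^2 .
\end{equation}

We fix $j$ and $z$, write $k=\xi v^j+\rho\,(v^j)^\perp$, and put $\tilde\chi(k,t)=\sum_{l\le N}(it\partial_\xi)^l\chi_j/l!$. Then
\[
|\tilde\chi|\le e^{C_0Nt},\qquad
|(\partial_t-i\partial_\xi)\tilde\chi|=\frac{t^N}{N!}|\partial_\xi^{N+1}\chi_j|\le C_0N(eC_0t)^N .
\]
For $g\in C_0^\infty(\R^2)$ let $F=e^{ix\cdot\zeta+\lambda z}(q/p_\beta)(\zeta,\lambda)\hat g(\zeta)$. On the support of $\tilde\chi$ this function is bounded and rapidly decreasing in $k$. It is holomorphic in $\xi+it$ away from the cut $\{\xi=0,\ t\ge|\rho|\}$. Its limits $F_\pm$ on the cut, as $\xi\to0^\pm$, correspond to $\lambda=\pm i\sqrt{t^2-\rho^2}$. On the cut we have $\tilde\chi=1$ if $j=0$, and $\tilde\chi=0$ otherwise. Stokes' formula therefore gives, for $0<\tau\le t_0$,
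\begin{equation}\label{stokes}
\begin{split}
4\pi^2E_jg(x)={}&\int\tilde\chi F\big|_{t=\tau}\,dk-\int_0^\tau\!\!\int F\,(\partial_t-i\partial_\xi)\tilde\chi\,dk\,dt\\
&+i\,1_{j=0}\int_0^\tau\!\!\int_{-t}^t(F_+-F_-)\,d\rho\,dt .
\end{split}
\end{equation}

Suppose that $v^j\cdot(x-y)\ge d$ for all $x\in\mathcal C\cap A_R$ and $y\in\operatorname{supp}g$, where $d\in\R$. We have $|q/p_\beta|\lesssim t^{-1}$ and $|e^{\lambda z}|\le1$, while $\hat g(\zeta)$ is the Fourier transform of $e^{tv^j\cdot y}g$. By Plancherel's theorem, the first two terms in \eqref{stokes} have $L^2(\mathcal C\cap A_R)$ norm
\begin{equation}\label{two}
\lesssim\Big(\tau^{-1}e^{C_0N\tau-\tau d}+e^{-N}\max(1,e^{-\tau d})\Big)\|g\|_{L^2},
\end{equation}
uniformly in $\beta$, $z$ and $N$. By density this also applies to the compactly supported $L^2$ functions used below.

\medskip
{\bf STEP 3.} We choose $N=\lfloor(\theta'-\theta)R/(2C_0)\rfloor$. For $g=T^{in}(\cdot,z)$ we take $d=(\theta'-\theta)R$ and $\tau=t_0$. Then the factor in \eqref{two} is $O(e^{-\kappa R})$. By \eqref{cut}, the last term in \eqref{stokes} produces $u_R$ in the limit \eqref{rep}.

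We split $T^{out}(\cdot,z)$ into pieces $g_L$ supported in $\theta L/2\le|y|\le\theta L$, with $L=R,2R,4R,\dots$. For these we take $d=-3L$ and $\tau=t_0/L$. Then the factor in \eqref{two} is $O(L)$. By \eqref{cut}, the last term in \eqref{stokes} is bounded on $A_R$ by $C\tau^2\|g_L\|_{L^1}\lesssim L^{-1}\|g_L\|_{L^2}$. The total contribution of $T^{out}(\cdot,z)$ is thus at most $C\sum_LL\|g_L\|_{L^2}\lesssim\||y|^sT^{out}\|$.
\end{proof}

\section{Regularity at infinity}\label{s:symb}

Let $S^{-a}$ denote the class of functions on $\R^2$ or $\overline\HH$ which, for large $|X|$, are smooth and satisfy $|\partial^\alpha u|\lesssim_\alpha|X|^{-a-|\alpha|}$ for all $\alpha$. Here we show that the wave does not oscillate at infinity.

\begin{proposition}\label{p:symb}
We have $\eta,\phi\in S^{-a}$ for all $0<a<\epsilon$.
\end{proposition}

Fix $b\in(1,1+\epsilon)$. We use the rescaled norms $\|u\|_{j,R}=\|u(R\,\cdot)\|_{H^j(A_1)}$, and the function
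\[
G=|D|^{-1}\partial_1^2\eta-\Delta\eta\in H^\infty(\R^2).
\]
The next lemma expresses the fact that $G$ is essentially quadratic.

\begin{lemma}\label{l:G}
Let $j\ge3$ and $m\ge1$. If $\|\nabla\eta\|_{j,R}\lesssim R^m$ for large $R$, then $\|G\|_{j,R}\lesssim R^{m-b}$ for large $R$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:symb}]
Fix $j\ge3$ and $s\in(1,b)$. By Lemma~\ref{l:vel}, the hypothesis of Lemma~\ref{l:G} holds with $m=j-b$. Suppose that it holds for some $m\in[1,j-b]$. For $|\alpha|=j$, the function $u=\partial^\alpha\partial_l\eta$ solves
\[
p(k,|k|)\hat u=k_l|k|\hat T,\qquad T=-i\partial^\alpha G .
\]
We apply Proposition~\ref{p:lin} with $\mu=\delta_0$, $\theta=\frac12$, $\theta'=\frac34$ and $T^{in}=-i\partial^\alpha(\chi(y/R)G)$. Here $\chi$ is a cutoff which is supported in $|y|\le\frac12$ and equals $1$ for $|y|\le\frac14$.

We have $\|T^{in}\|\lesssim1$. Lemma~\ref{l:G} gives $\|T^{out}\|_{L^2(A_L)}\lesssim L^{1-j+m-b}$ for $L\ge R/4$. Since $s+1-j+m-b\le s+1-2b<0$, dyadic summation yields
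\[
\||y|^sT^{out}\|\lesssim R^{s+1-j+m-b}.
\]
In \eqref{tail} we have $|\widetilde{T^{in}}|\lesssim t^je^{tR/2}\|G\|_{L^1(|y|\le R)}\lesssim t^je^{tR/2}R$. Hence on $\mathcal C\cap A_R$
\[
|u_R|\lesssim R\int_0^\infty t^{j+1}e^{-tR/4}\,dt\lesssim R^{-j-1}.
\]
Covering $A_R$ with finitely many cones, we get $\|\nabla^{j+1}\eta\|_{L^2(A_R)}\lesssim R^{s+1-j+m-b}$, and therefore
\[
\|\nabla\eta\|_{j,R}\lesssim R^{m-(b-s)} .
\]

After finitely many iterations we arrive at $\|\nabla\eta\|_{j,R}\lesssim R$. The point is that this exponent does not depend on $j$. We interpolate with $\|\nabla\eta\|_{0,R}\lesssim R^{-b}$, taking $j$ large, to obtain $\|\nabla\eta\|_{l,R}\lesssim R^{-b'}$ for all $l$ and all $b'<b$. This proves the assertion for $\eta$.

After rescaling the region $|X|\approx R$ to unit size, the free surface is now uniformly smooth, and the Neumann data are $O(R^{-b'})$ in every $C^l$ norm. Schauder estimates and Lemma~\ref{l:vel} give the desired bounds for $\phi$ in $\Omega$, and \eqref{taylor} transfers them to $\HH$.
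\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:G}]
Put $\delta=R^{-b}$, $r=j+\frac12$ and $\eta_R(x)=R^{-1}\eta(Rx)$. Let $\tilde\eta$ be the product of $\eta_R$ with a fixed annular cutoff which equals $1$ for $\frac14\le|x|\le4$. Then
\[
\|\tilde\eta\|_{W^{1,\infty}}\lesssim\delta,\qquad \|\tilde\eta\|_{H^{j+1}}\lesssim R^m .
\]

\medskip
{\bf STEP 1.} We flatten the surface with a regularizing map, as in \cite{Lannes}. For a mollifier $\varrho$ set
\[
Z(x,z)=\int\varrho(y)\tilde\eta(x+zy)\,dy,\qquad\Theta(x,z)=(x,z+Z(x,z))
\]
on $D_0=\{\frac14<|x|<4,\ -1<z<0\}$. Then $\|\nabla Z\|_{L^\infty}\lesssim\delta$ and $\|\nabla Z\|_{H^r(D_0)}\lesssim R^m$. The function $\Phi=R^{-1}\phi(R\Theta)$ satisfies $|\nabla\Phi|\lesssim\delta$, and solves
\[
\Delta\Phi=\dv F\ \text{ in }D_0,\qquad \partial_z\Phi=F_3+\partial_1\tilde\eta\ \text{ on }z=0 .
\]
Here $F=(I-\mathbf A)\nabla\Phi$, and $\mathbf A=\det(D\Theta)(D\Theta^TD\Theta)^{-1}$ is a smooth function of $\nabla Z$ which equals $I$ at zero.

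Let $D''\subset D'\subset D_0$ be regions of the same shape, and let $\chi$ be a cutoff which equals $1$ near $\overline{D''}$ and vanishes near the sides and the bottom of $D'$. The Moser estimates give
\[
\|\chi F\|_{H^r(\HH)}\lesssim\delta\big(\|\nabla\Phi\|_{H^r(D')}+R^m\big).
\]
Let $\Phi_0=e^{z|D|}|D|^{-1}\partial_1\tilde\eta$, and let $\Phi_1$ be the variational solution in $\HH$ of $\Delta\Phi_1=\dv(\chi F)$ with $\partial_z\Phi_1=\chi F_3$ on $z=0$. Then
\[
\|\nabla\Phi_0\|_{H^r(\HH)}\lesssim R^m,\qquad\|\nabla\Phi_1\|_{H^r(\HH)}\lesssim\|\chi F\|_{H^r(\HH)} .
\]
Near $\overline{D''}$ the difference $\Phi-\Phi_0-\Phi_1$ is harmonic with zero Neumann data. Its gradient is $O(\delta)$ in $L^2$, and hence also in $H^r(D'')$. Thus
\[
\|\nabla(\Phi-\Phi_0)\|_{H^r(D'')}\lesssim\delta\big(\|\nabla\Phi\|_{H^r(D')}+R^m\big).
\]
By Lemma~\ref{l:vel}, $\|\nabla\Phi\|_{H^r(D_0)}$ is bounded by some power of $R$. We iterate the last inequality on finitely many nested regions whose tops contain $\overline{A_1}$. On the smallest one we obtain
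\begin{equation}\label{Phi}
\|\nabla\Phi\|_{H^r}\lesssim R^m,\qquad\|\nabla(\Phi-\Phi_0)\|_{H^r}\lesssim\delta R^m .
\end{equation}

\medskip
{\bf STEP 2.} By the second equation in \eqref{bc},
\[
G=\Big(|D|^{-1}\partial_1^2\eta-\partial_1[\phi(x,\eta(x))]\Big)+\Big(V_3\partial_1\eta-\tfrac12|V|^2\Big)+\K .
\]
After rescaling, the first term equals
\[
\partial_1(\Phi_0-\Phi)|_{z=0}+|D|^{-1}\partial_1(\partial_1\eta_R-\partial_1\tilde\eta).
\]
The trace is $O(\delta R^m)$ in $H^j(A_1)$ by \eqref{Phi}. The function $\partial_1\eta_R-\partial_1\tilde\eta$ vanishes near $\overline{A_1}$ and is $O(R^{-1})$ in $L^2(\R^2)$. So its Riesz transform is $O(R^{-1})$ in $H^j(A_1)$, and $R^{-1}\le\delta R^m$.

For the second term, \eqref{Phi} and the Moser estimates give $\|V\|_{j,R}\lesssim R^m$. Since $|V|+|\nabla\eta|\lesssim\delta$ on $A_R$, this term is also $O(\delta R^m)$.

Finally, interpolation with the bound $\|\nabla\eta\|_{2j,R}\lesssim R^{2j}$ from Lemma~\ref{l:vel} gives $\|\nabla\eta\|_{j+1,R}\lesssim R^{m+2}$. Hence $\|\K\|_{j,R}\lesssim R^{-1}\delta^2R^{m+2}\le\delta R^m$.
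\end{proof}

\section{Algebraic tails}\label{s:tails}

This section contains the nonlinear obstruction.

\begin{proposition}\label{p:rapid}
The functions $\eta$ and $\phi$ are Schwartz, on $\R^2$ and $\overline\HH$ respectively.
\end{proposition}

We write $\M$ for the space of multipoles on $\HH$, and also for the space of their traces on $z=0$. Odd $z$ derivatives of $|X|^{-1}$ have zero trace, and even ones can be converted into horizontal derivatives. So the traces are exactly the linear combinations of the functions $\partial_x^\alpha|x|^{-1}$. For $|\alpha|\ge1$ and $x_2\ne0$ we have
\begin{equation}\label{line}
\int_\R\partial_1^{\alpha_1}\partial_2^{\alpha_2}|x|^{-1}\,dx_1=
\begin{cases}0,&\alpha_1\ge1,\\ 2(-1)^{\alpha_2}(\alpha_2-1)!\;x_2^{-\alpha_2},&\alpha_1=0.\end{cases}
\end{equation}
It is essential that the right hand side is a power of $x_2$, and not of $|x_2|$.

\begin{lemma}\label{l:mult}
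Let $a>0$ be noninteger.

a) Let $u\in S^{-a_0}$ on $\R^2$ for some $a_0>0$. If $\partial_1u\in S^{-a-1}$ then $u\in S^{-a}$. If $\partial_1u\in\M+S^{-a-1}$ then $u\in\M+S^{-a}$.

b) If $\psi\in\M+S^{-a}$ then $\phi\in\M+S^{-a}$. If $\psi\in S^{-a}$, then the multipole can be taken odd in $z$.
\end{lemma}

\begin{proof}
a) For the first claim we integrate $\partial_1\partial^\alpha u$ from $x_1=+\infty$ or from $x_1=-\infty$, according to the sign of $x_1$. For the second, write
\[
\partial_1u=\sum_{|\alpha|<a}c_\alpha\partial^\alpha|x|^{-1}\mod S^{-a-1}.
\]
Here $c_0=0$, since $\partial_1u=o(|x|^{-1})$. For large $|x_2|$ we have $\int\partial_1u\,dx_1=0$, so \eqref{line} shows that $c_\alpha=0$ whenever $\alpha_1=0$. The sum is therefore $\partial_1u_0$ with $u_0\in\M$, and we apply the first claim to $u-u_0$.

b) We subtract from $\phi$ a multipole with the appropriate trace, cut off near the origin, and apply Lemma~\ref{l:dir}. The derivatives of the remainder are controlled by rescaled Schauder estimates, as $f$ is Schwartz.
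\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rapid}]
Let $n$ be the supremum of all $a$ for which $\eta,\phi\in S^{-a}$. By Proposition~\ref{p:symb}, $n>0$. We assume by contradiction that $n$ is finite. Since
\[
V(x)-\nabla\phi(x,0)=\eta\int_0^1\partial_z\nabla\phi(x,t\eta)\,dt,
\]
the relations \eqref{taylor} and \eqref{g} show that for $a>0$
\begin{equation}\label{quad}
\eta,\phi\in S^{-a}\quad\Longrightarrow\quad g_1,g_2\in S^{-2a-2}.
\end{equation}

\medskip
{\bf STEP 1.} We identify the leading term. Take a noninteger $a>0$ with $n-1<a<n$. By \eqref{lin} and \eqref{quad} we have $\partial_1\psi\in S^{-a-2}$, so $\psi\in S^{-a-1}$. We apply Lemma~\ref{l:mult}(b), and then part (a) to $\partial_1\eta=\partial_z\phi-g_1$. This gives
\[
\phi-\phi_*\in S^{-a-1},\qquad\eta-\eta_*\in S^{-a-1},
\]
with $\phi_*,\eta_*\in\M$. As $\eta,\phi\in S^{-a}$, we may take both multipoles to be homogeneous of degree $-m$, where $m$ is the integer in $(a,a+1)$. They satisfy
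\begin{equation}\label{lead}
\phi_*=0,\qquad\partial_z\phi_*=\partial_1\eta_*\qquad\text{on }z=0 .
\end{equation}

If $\partial_1\eta_*\equiv0$, then $\eta_*=0$, and also $\phi_*=0$ because its Cauchy data vanish. This is impossible since $a+1>n$. Thus $\partial_1\eta_*\not\equiv0$. It follows that $n=m$ is an integer and that $\eta,\phi\in S^{-n}$. Choosing $a=n-\frac12$, we have
\begin{equation}\label{lead2}
\phi-\phi_*,\ \eta-\eta_*\in S^{-n-\frac12},\qquad g_1,g_2\in S^{-2n-2}.
\end{equation}

\medskip
{\bf STEP 2.} We continue the expansion up to the order where the nonlinearity appears. Suppose that $\eta\in\M+S^{-a}$, with $a<2n$ a half-integer. By \eqref{lin}, \eqref{lead2} and Lemma~\ref{l:mult} we obtain in succession
\[
\partial_1\psi\in\M+S^{-a-2},\qquad \psi,\phi\in\M+S^{-a-1},\qquad\partial_1\eta\in\M+S^{-a-2},
\]
and then $\eta\in\M+S^{-a-1}$. By induction,
\begin{equation}\label{far}
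\eta\in\M+S^{-2n-\frac12}.
\end{equation}

\medskip
{\bf STEP 3.} We integrate the Bernoulli equation in the direction of motion. From \eqref{g}, \eqref{lead} and \eqref{lead2} we get
\[
g_2=-\eta_*\partial_1^2\eta_*-\tfrac12(\partial_1\eta_*)^2+O(|x|^{-2n-\frac52}).
\]
For large $|x_2|$ we integrate $\partial_1\psi=\Delta\eta+g_2$ over $x_1\in\R$. Using \eqref{far} and \eqref{line} for $\Delta\eta$, and integrating by parts in $g_2$, we find
\[
0=\sum_{l=2}^{2n+1}c_l\,x_2^{-l}+\frac12\int_\R(\partial_1\eta_*)^2\,dx_1+O(|x_2|^{-2n-\frac32}),
\]
with the same constants $c_l$ for both signs of $x_2$. The integral is positively homogeneous of degree $-2n-1$ in $x_2$. Hence $c_l=0$ for $l\le2n$, and
\[
\frac12\int_\R(\partial_1\eta_*)^2\,dx_1=-c_{2n+1}\,x_2^{-2n-1},\qquad x_2\neq0 .
\]
The left hand side is nonnegative and the right hand side is odd, so both vanish. Then $\partial_1\eta_*\equiv0$, which contradicts Step 1.
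\end{proof}

\section{Rapidly decaying waves}\label{s:uc}

\subsection{Exponential decay}
Rapid decay does not by itself force a harmonic function in a half-space to vanish, but exponential decay does. So our next goal is the following.

\begin{proposition}\label{p:exp}
There is $\kappa>0$ such that $\eta=O(e^{-\kappa|x|})$, and $\phi=O(e^{-\kappa|X|})$ in $\HH$.
\end{proposition}

We will bound the tail of the solution by the tail of its square. Arguments of this kind appear for other solitary wave problems in \cite{BL,HL}. Here it matters that the linear estimates lose only a factor arbitrarily close to $1$ in the radius.

For a bounded, rapidly decreasing function $u$ on $\R^2$ or $\HH$ we set
\[
L_N(u)=\sup_X|X|\,|u(X)|^{1/N},\qquad N>0 .
\]
This is the smallest $L$ for which $|u|\le(L/|X|)^N$. For a finite family of functions we take the maximum. Then
\begin{equation}\label{LN}
L_N(u^2)=L_{N/2}(u),\qquad L_N(u)\le(1+\|u\|_{L^\infty})^{1/N}L_{N'}(u)\quad\text{for }N\le N'.
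\end{equation}
We write $u\preceq w$ if for every $\gamma>1$ there is a constant $C$ such that
\[
L_N(u)\le\gamma L_{\gamma N}(w)+CN,\qquad N\ge1 .
\]
By \eqref{LN} it is enough to check this for large $N$, and along any sequence which tends to infinity with bounded gaps. The relation is transitive, and $u\preceq w$ implies $u^2\preceq w^2$. If $u_1,u_2\preceq w$ and $|u|\lesssim|u_1|+|u_2|$ near infinity, then $u\preceq w$.

We also have $u\preceq w$ if for each $\theta\in(0,1)$ there are $C,\kappa>0$, independent of $N\ge1$, such that
\begin{equation}\label{crit}
|u(X)|\le C\left[\Big(\frac{L_N(w)}{\theta|X|}\Big)^N+e^{-\kappa|X|}\right]^\theta,\qquad|X|\ge C .
\end{equation}
Indeed, this gives $L_{\theta N}(u)\le C^{1/(\theta N)}\theta^{-1}L_N(w)+C'N$.

\begin{lemma}\label{l:prec}
Let $u$ be a Schwartz function on $\R^2$ or $\overline\HH$.

a) We have $\langle X\rangle^m\partial^\alpha u\preceq u$ for all $m$ and $\alpha$.

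b) On $\R^2$ we have $u\preceq\partial_1u$.

c) On $\HH$ we have $u\preceq(u|_{z=0},\Delta u)$.
\end{lemma}

\begin{proof}
We use \eqref{interp} with an exponent in $(\theta,1)$, and absorb the weight by the rapid decay of $u$. This gives $\langle X\rangle^m|\partial^\alpha u(X)|\lesssim\sup_{B(X,1)}|u|^\theta$, which implies \eqref{crit} and proves (a).

Integrating in $x_1$ away from the origin, we get $|u(x)|\lesssim\sup_{|y|\ge|x|}\langle y\rangle^2|\partial_1u(y)|$. So (b) follows from (a).

For (c) we apply Lemma~\ref{l:dir} with $a=N$ a half-integer and $M=L_N(u|_{z=0},\langle X\rangle^2\Delta u)^N$. The multipole vanishes because $u$ decays rapidly. Hence
\[
L_N(u)\le(2C_\theta)^{1/N}\theta^{-1}L_N(u|_{z=0},\langle X\rangle^2\Delta u),
\]
and we conclude by (a).
\end{proof}

The main step is a similar bound for the boundary operator.

\begin{lemma}\label{l:W}
Let $W=(\partial_1^2\phi-\Delta_x\partial_z\phi)|_{z=0}$. Then $\partial_1^2\psi\preceq(W,f)$.
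\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:exp}]
Let $U=(\eta,\phi|_\HH)$ and $U^2=(\eta^2,\phi^2|_\HH)$. By \eqref{f}, \eqref{g} and Taylor's formula, for large $|x|$ we have
\[
|f(x,z)|\lesssim\eta(x)^2\,1_{[-h,0]}(z),\qquad
|g_1|+|g_2|\lesssim\sum_{|\alpha|\le2}\big(|\partial^\alpha\eta(x)|^2+|\partial^\alpha\phi(x,0)|^2\big).
\]
Thus $f,g_1,g_2\preceq U^2$. These functions are Schwartz, so also $W=\partial_1g_2-\Delta g_1\preceq U^2$.

Lemma~\ref{l:W} and Lemma~\ref{l:prec}(b) give $\psi\preceq U^2$. Then $\phi\preceq U^2$ by Lemma~\ref{l:prec}(c), and finally $\eta\preceq\partial_1\eta=\partial_z\phi|_{z=0}-g_1\preceq U^2$.

We have shown that $U\preceq U^2$. With $\gamma=\frac43$ and \eqref{LN}, this reads
\[
\frac{L_N(U)}N\le\frac89\cdot\frac{L_{2N/3}(U)}{2N/3}+C,\qquad N\ge1 .
\]
Iterating, we obtain $L_N(U)\le C'N$, that is, $|U(X)|\le(C'N/|X|)^N$. We choose $N=|X|/(eC')$.
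\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:W}]
Let $\mu=\delta_0+dz$ on $[-h,0]$. Set $T(y,0)=W(y)$, and $T(y,z)=\Delta_yf(y,z)$ for $z<0$. We write $Y=(y,z)$ and $dS=T\,dy\,d\mu$. If $H$ is harmonic, and grows at most polynomially in $\HH$ together with its derivatives, then Green's formula gives
\begin{equation}\label{green}
\int H\,dS=\int_{z=0}\psi\,(\partial_1^2-\Delta_y\partial_z)H\,dy .
\end{equation}
Taking $H=e^{-ik\cdot y+|k|z}$, we see that $u=\partial_1^2\psi$ solves $p(k,|k|)\hat u=k_1^2\,\widetilde T(k,|k|)$. We apply Proposition~\ref{p:lin} with any $\theta<\theta'<1$, with $s=2$, and with $T^{in}=1_{|Y|\le\theta R}\,T$.

Let $L=L_N(w)$, where $w=(\langle y\rangle^4W,\langle Y\rangle^4\Delta_yf)$. Uniformly in $N$ and $R$ we have
\begin{equation}\label{mom}
\|T^{in}\|\lesssim1,\qquad\||y|^2T^{out}\|\lesssim\Big(\frac L{\theta R}\Big)^N,\qquad\int|Y|^N\,d|S|\lesssim L^N .
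\end{equation}

It remains to estimate the tail $u_R$, and here there is a cancellation. With $\zeta,\lambda$ as in \eqref{tail}, put $\ell_\pm=-i\zeta\cdot y\pm\lambda z$. The Cauchy--Schwarz inequality gives $|\ell_\pm|\le t|Y|$, and on the support of $S$ we have $|\ell_+-\ell_-|\le2ht$. The bracket in \eqref{tail} equals
\[
\frac{\zeta_1^2}{p(\zeta,\lambda)p(\zeta,-\lambda)}\int_{|Y|\le\theta R}H\,dS,\qquad
H=p(\zeta,-\lambda)e^{\ell_+}-p(\zeta,\lambda)e^{\ell_-}.
\]
We expand $H=\sum_{m\ge0}H_m$ into terms which are homogeneous in $(\zeta,\lambda)$,
\[
H_m=\zeta_1^2\,\frac{\ell_+^{m+1}-\ell_-^{m+1}}{(m+1)!}+\lambda^3\,\frac{\ell_+^m+\ell_-^m}{m!} .
\]
On the support of $S$ these satisfy $|H_m|\lesssim t^3(t|Y|)^m/m!$.

Whenever $\lambda^2=\zeta\cdot\zeta$, the function $H$ is harmonic and $(\partial_1^2-\Delta_y\partial_z)H=0$ on $z=0$. By homogeneity each polynomial $H_m$ has the same two properties. So $\int H_m\,dS=0$ by \eqref{green}.

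For $m<N$ we use this to replace the region $|Y|\le\theta R$ by its complement, and for $m\ge N$ we do not. In both cases $|Y|^m\le(\theta R)^{m-N}|Y|^N$ on the region of integration. Summing in $m$ and using \eqref{mom}, we obtain
\[
\Big|\int_{|Y|\le\theta R}H\,dS\Big|\lesssim t^3e^{t\theta R}\Big(\frac L{\theta R}\Big)^N .
\]
On $\mathcal C\cap A_R$ we have $|e^{ix\cdot\zeta}|\le e^{-t\theta R}$. Since also $|p(\zeta,\pm\lambda)|\gtrsim t^2$, it follows that $|u_R|\lesssim(L/\theta R)^N$ there.

Summing \eqref{linest} over finitely many cones, we arrive at
\[
\|u\|_{L^2(A_R)}\lesssim R\Big(\frac L{\theta R}\Big)^N+e^{-\kappa R},
\]
uniformly in $N$. We take $R=|x|-1$ and apply \eqref{interp} to $\langle x\rangle^{-1}u$. As $\theta$ is arbitrary, this gives \eqref{crit} for $\langle x\rangle^{-1}u$. By Lemma~\ref{l:prec}(a) we conclude that $u\preceq\langle x\rangle^{-1}u\preceq w\preceq(W,f)$.
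\end{proof}

\subsection{Conclusion of the proofs}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:ext}]
For $z\le-h$ the function $\phi$ is harmonic and decaying, so
\[
\hat\phi(k,z)=e^{|k|(z+h)}\hat\phi(k,-h).
\]
By Proposition~\ref{p:exp} the left hand side is $O(e^{-\kappa|z|/2})$. Hence $\hat\phi(k,-h)=0$ for $|k|<\kappa/2$. The same proposition shows that $\hat\phi(\cdot,-h)$ is real analytic, so $\phi=0$ for $z\le-h$.

By analytic continuation, $\phi$ vanishes in $\Omega$ outside a large ball. Then \eqref{bc} gives $\partial_1\eta=0$, and so $\eta=0$, for large $|x|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let first $c\ne0$. By Theorem~\ref{t:ext} and analyticity, $\nabla\phi=0$ in the connected set $\Omega$. The kinematic condition then says that $e_1$ is tangent to $\Gamma$, so $\Gamma$ is invariant under translations in $x_1$. As it agrees with a horizontal plane outside a ball, it is that plane.

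Let now $c=0$. The arguments of Section~\ref{s:half} still apply, with the linear terms $\partial_1\eta$ and $V_1$ removed from the two equations in \eqref{bc}. The restriction $a'<1+\epsilon$ in the proof of Lemma~\ref{l:vel} came only from the term $\partial_1\eta$, so the iteration there now reaches every exponent below $2$. In particular $\nabla\phi=O(|X|^{-7/4})$, and $\phi=O(|X|^{-3/4})$ after subtracting a constant. Green's formula gives
\[
\int_{\Omega\cap B(0,R)}|\nabla\phi|^2\,dX=O(R^{-1/2}),
\]
so $\phi$ is constant and $\Gamma$ is a minimal surface. The height $z$ is harmonic on $\Gamma$ and has a limit at infinity. By the maximum principle, $\Gamma$ is a horizontal plane.
\end{proof}

\subsection{Further comments on forced waves}\label{s:comments}
Theorem~\ref{t:ext} does not see what happens inside a ball, so it applies equally to flows with a localized forcing. For example:

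\begin{corollary}
Let $c\neq0$, and add to the last equation in \eqref{ww} a continuous, compactly supported pressure $P$ on $\Gamma$. If the resulting problem has a solution which satisfies \eqref{decay}, then $P=0$.
\end{corollary}

Indeed, the proof of Theorem~\ref{t:main} shows that $\phi$ is constant and $\Gamma$ is flat, and then the Bernoulli equation reduces to $P=0$.

The linearized problem behaves differently. The functions
\[
\phi=(\partial_1^2-\partial_z^3)\,\partial_1\partial_z|X|^{-1},\qquad\eta=-\partial_1^2|x|^{-3}
\]
satisfy \eqref{decay}, and away from the origin they solve \eqref{lin} with $f=g_1=g_2=0$. It is the quadratic term in Step 3 of Proposition~\ref{p:rapid} which prevents them from being the far field of an actual wave.

\end{document}
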